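\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bfi}{\mathbf i}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fD}{\mathfrak D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Random Point Interactions with Arbitrary Distributions}
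\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the almost sure spectral type of the Laplacian on the line with i.i.d.\ point interactions and spacings, for every choice of the underlying distribution. Apart from the free and periodic cases there are two possibilities, distinguished by one explicit integral: either the spectrum is pure point, or it is pure point below zero and purely singular continuous above zero. If the spacings have a logarithmic moment, then spectral and dynamical localization hold with no assumption on the size of the couplings. The same proof gives localization for the one-dimensional Anderson model with any nonconstant i.i.d.\ potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Point interactions are among the oldest solvable models of a disordered solid; see \cite{AGHH}. Localization for random $\delta$-couplings with a sufficiently regular distribution goes back to Delyon, Simon, and Souillard \cite{DSS}. Damanik, Fillman, Helman, Kesten, and Sukhtaiev \cite{DFHKS} allowed general self-adjoint vertex conditions, random spacings, and singular distributions. Their main theorem is a dichotomy: either the model is free or periodic up to a gauge transformation, or it is spectrally and dynamically localized. They assume that the vertex matrices are bounded and that the spacings lie in a compact subset of $(0,\infty)$.

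Restrictions on the tails are common to the known proofs of localization for singular distributions. For the discrete Anderson model with potential $v$, Carmona, Klein, and Martinelli \cite{CKM} require $\bbE|v|^\alpha<\infty$ for some $\alpha>0$, and fractional moments are also assumed in \cite{MS,Ra}. The weakest hypothesis known to us is that of Hurtado \cite{Hu}, who proves spectral localization when $\bbE(\log^+|v|)^p<\infty$ for some $p>11$. No moments are needed if $v$ has a bounded density \cite{AM}. Cranston, Molchanov, and Squartini \cite{CMS} studied half-line models whose heavy-tailed barriers and gaps have densities. They observed that very long gaps can produce singular continuous spectrum, as they do for sparse potentials \cite{SS}.

This paper removes all assumptions on the distribution. The dichotomy of \cite{DFHKS} then becomes a trichotomy, and we find the exact criterion that separates its two disordered cases. We also remove the moment condition for the Anderson model.

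Lyapunov exponents may be infinite in this generality, and the proof does not use them. It has two main ingredients. The first, Theorem~\ref{t:trans}, says that at a fixed energy the solutions coming from the left and from the right are transversal at many vertices. It is a quantitative form of the invariant measure criterion of Furstenberg \cite{Fu} and Ledrappier \cite{Le}. Exponential estimates for random walks without moment conditions were obtained earlier, by a different method, by Gou\"ezel \cite{Go}. The second ingredient, Theorem~\ref{t:key}, turns this into a statement about eigenfunctions by means of the orthogonal reproducing kernels of de Branges \cite{dB} and Clark \cite{Cl}. It replaces the Wegner estimate and the elimination of double resonances, and it needs no upper bound on transfer matrices. As in \cite{JZ}, one part of the sample selects the energies and an independent part supplies the small probability. The passage to infinite volume uses eigenfunction correlators, following \cite{KS,AW}.

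\subsection{Main results}
Write $\bu(x)=(u(x),u'(x))^\top$. A self-adjoint condition at a vertex $t$ is of one of two types \cite{ADK}. A \emph{connected} condition has the form $\bu(t^+)=V\bu(t^-)$, where
\[
V\in\mathscr M_{\rm conn}:=\{e^{\bfi\theta}B:\theta\in\R,\ B\in\SL(2,\R)\}.
\]
A \emph{separated} condition requires $\bu(t^-)$ and $\bu(t^+)$ to lie in the complex spans of two prescribed real lines. Let $\mathscr M_{\rm sep}$ be the set of such pairs of lines, and let $\mathscr M$ be the disjoint union of $\mathscr M_{\rm conn}$ and $\mathscr M_{\rm sep}$.

\begin{hypothesis}\label{hyp}
$\wti\mu$ is a Borel probability measure on $\mathscr A=(0,\infty)\times\mathscr M$, and $(\Omega,\mu)=(\mathscr A,\wti\mu)^\Z$.
\end{hypothesis}

For $\omega=\{\omega_j\}=\{(\ell_j,V_j)\}\in\Omega$, put $t_0=0$ and $t_j-t_{j-1}=\ell_j$. We call $\Delta_j=(t_{j-1},t_j)$ the $j$th \emph{cell} and denote its indicator function by $\chi_j$. The operator $H_\omega u=-u''$ acts on those $u\in L^2(\R)$ that are $H^2$ on each cell, have $\sum_j\|u''\|^2_{L^2(\Delta_j)}<\infty$, and satisfy the condition $V_j$ at each $t_j$. It is almost surely self-adjoint; see Section~\ref{s:setup}.

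We call $\wti\mu$ \emph{degenerate} if it is concentrated on $\{(\ell,e^{\bfi\theta}I_2):\ell>0,\theta\in\R\}$, or on $\{(\ell,e^{\bfi\theta}B):\theta\in\R\}$ for a single pair $(\ell,B)$. For $(\ell,V)$ with law $\wti\mu$, set
\[
X=1+\log\|V\|,\qquad Y=1+\log^+\ell,
\]
with $X=\infty$ if $V$ is separated. Define
\begin{equation}\label{J}
\fa(y)=\bbE\min(X,y),\qquad U(y)=\frac{y}{\fa(y)},\qquad J=\bbE\,U(Y)\in[1,\infty].
\end{equation}

\begin{theorem}\label{t:main}
Assume Hypothesis~\ref{hyp}. The following hold for $\mu$-almost every $\omega$.

{\rm(i)} If $\wti\mu$ is degenerate, then $H_\omega$ has purely absolutely continuous spectrum.

{\rm(ii)} If $\wti\mu$ is nondegenerate and $J<\infty$, then $L^2(\R)$ has an orthonormal basis of eigenfunctions $\psi$ of $H_\omega$, each of which satisfies
\begin{equation}\label{decay}
\|\chi_n\psi\|\le C_\psi e^{-c_\psi|n|},\quad n\in\Z,\qquad\text{for some }C_\psi,c_\psi>0.
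\end{equation}

{\rm(iii)} If $\wti\mu$ is nondegenerate and $J=\infty$, then the range of $\chi_{(-\infty,0)}(H_\omega)$ has such a basis. The spectrum contains $[0,\infty)$ and is purely singular continuous there.
\end{theorem}

\begin{theorem}\label{t:dyn}
Assume Hypothesis~\ref{hyp} with $\wti\mu$ nondegenerate. There is a discrete set $\fD\subset\R$ such that the following hold for every compact interval $I\subset\R\setminus\fD$.

{\rm(i)} There are random variables $Q_n$ and constants $C,c>0$ such that $\bbE Q_n\le Ce^{-c|n|}$ and, almost surely,
\[
\sup_{|g|\le\chi_I}\|\chi_n\,g(H_\omega)\chi_0\|\le\sqrt{(1+\ell_0)(1+\ell_n)}\;Q_n,\qquad n\in\Z,
\]
where the supremum is over Borel functions.

{\rm(ii)} If $\bbE\log^+\ell<\infty$, then almost surely, for all $p>0$ and all compact $\mathcal K\subset\R$,
\[
\sup_{t\in\R}\big\||x|^p\chi_I(H_\omega)e^{-\bfi tH_\omega}\chi_{\mathcal K}\big\|<\infty.
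\]
The null set does not depend on $I$. If $\bbE\ell<\infty$, then $|x|^p$ may be replaced by $e^{c'|x|}$ for some $c'=c'(I)>0$.
\end{theorem}

\begin{theorem}\label{t:And}
Let $(Hu)(n)=u(n+1)+u(n-1)+v_nu(n)$ on $\ell^2(\Z)$, where the $v_n$ are i.i.d.\ real random variables that are not almost surely constant. For every compact interval $I$ there are $C,c>0$ such that
\[
\bbE\sup_{|g|\le\chi_I}|\langle\delta_n,g(H)\delta_0\rangle|\le Ce^{-c|n|},\qquad n\in\Z.
\]
Almost surely, $H$ has pure point spectrum and its eigenfunctions decay exponentially.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Since $J\le\bbE Y$, the condition $\bbE\log^+\ell<\infty$ gives localization for every nondegenerate model. If $\bbE X<\infty$, then this condition is equivalent to $J<\infty$. It is therefore the optimal hypothesis on the spacings alone.
\item If $\bbE\ell<\infty$, then $t_n/n\to\bbE\ell$, so \eqref{decay} is exponential decay in $x$. Thus Theorems~\ref{t:main} and \ref{t:dyn} extend \cite[Theorem 1.2]{DFHKS}. In the bounded case, \cite{DFHKS} also identifies the decay rate with the Lyapunov exponent, which we do not attempt. For the Anderson model with bounded potential, exponential decay in expectation is due to Ge and Zhao \cite{GZ}.
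\item The set $\fD$ cannot be omitted in general, because critical energies produce transport in the random Kronig--Penney model \cite{DKS}. We do not decide whether Theorem~\ref{t:dyn}(ii) remains true when $J<\infty=\bbE\log^+\ell$.
\item Integrals of the form \eqref{J} are known from the work of Erickson \cite{Er} on random walks with undefined mean, and of Goldie and Maller \cite{GM} on perpetuities.
\end{enumerate}
\end{remark}

For example, $\delta$- and $\delta'$-interactions on $\Z$ are localized for any nonconstant i.i.d.\ couplings. With exponentially distributed spacings, they are localized unless the couplings vanish almost surely. If $\wti\mu(X>y)\asymp y^{-\alpha}$ and $\wti\mu(Y>y)\asymp y^{-\beta}$ with $\alpha,\beta\in(0,1)$, then $U(y)\asymp y^\alpha$. The positive spectrum is then pure point for $\beta>\alpha$ and singular continuous for $\beta\le\alpha$.

\section{Ergodic Setup and Transversality}

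\subsection{Ergodic Setup}\label{s:setup}
We write $H=H_\omega$. Fix $\ell_*\in(0,1]$ with $\wti\mu(\ell\ge\ell_*)>0$, and call a cell \emph{wide} if its length is at least $\ell_*$. Almost surely there are infinitely many wide cells in both directions. On an interval of length $\ell_*$ we have
\begin{equation}\label{sob}
\sup|\bu|\le C(\|u\|+\|u''\|).
\end{equation}
Cutting off inside distant wide cells therefore shows that the compactly supported elements of $\dom H$ are dense in the graph norm. The restriction of $H$ to these elements is symmetric and has adjoint $H$. Hence $H$ is self-adjoint; compare \cite{KMN}.

Suppose that separated conditions have probability $\rho>0$. Then $\fa(y)\ge\rho y$, so $J<\infty$. Almost surely $H$ is a direct sum of operators with compact resolvent on bounded intervals, which gives Theorem~\ref{t:main}(ii). Also $\chi_ng(H)\chi_0=0$ outside an event of probability $(1-\rho)^{|n|}$, which gives Theorem~\ref{t:dyn}(i) with $\fD=\emptyset$.

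Suppose instead that all conditions are connected. Multiplication by a unimodular function that is constant on each cell removes the phases, so we may assume $V_j=B_j\in\SL(2,\R)$. If $\wti\mu$ is degenerate, then $H$ is equivalent to the free Laplacian or to a periodic operator. This gives Theorem~\ref{t:main}(i), as in \cite[Remark 1.3]{DFHKS}. From now on, then, we assume the following.

\begin{hypothesis}\label{hyp2}
$\wti\mu$ is a probability measure on $(0,\infty)\times\SL(2,\R)$. Its support contains points $(\ell^{(1)},B^{(1)})$ and $(\ell^{(2)},B^{(2)})$ with $B^{(1)}\ne\pm I_2$ and $(\ell^{(2)},B^{(2)})\ne(\ell^{(1)},\pm B^{(1)})$.
\end{hypothesis}

A \emph{solution at energy $z$} satisfies $-u''=zu$ on the cells, together with the vertex conditions. The vectors $\bu_j:=\bu(t_j^+)$ obey
\[
\bu_j=M_j(z)\bu_{j-1},\quad M_j(z)=B_jT(z,\ell_j),\quad
T(z,\ell)=\begin{bmatrix}\cos\sqrt z\ell&\frac{\sin\sqrt z\ell}{\sqrt z}\\-\sqrt z\sin\sqrt z\ell&\cos\sqrt z\ell\end{bmatrix}.
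\]
Put $W(a,b)=a_1b_2-a_2b_1$. Solutions $u$ and $v$ at energies $z$ and $\zeta$ satisfy the Lagrange identity
\begin{equation}\label{lag}
W(\bu_j,\mathbf v_j)-W(\bu_i,\mathbf v_i)=(z-\zeta)\int_{t_i}^{t_j}uv\,dx .
\end{equation}
By \eqref{sob} and \eqref{lag}, two solutions at the same energy that are square integrable at the same end are proportional. In particular, eigenvalues are simple. For fixed $E$, the numbers $\bbE\tr(\chi_j\chi_{\{E\}}(H))$ do not depend on $j$ and have sum at most $1$. Thus
\begin{equation}\label{noatom}
\text{a given $E\in\R$ is almost surely not an eigenvalue.}
\end{equation}

\subsection{Transversality at a Fixed Energy}
Let $M^{(s)}(z)=B^{(s)}T(z,\ell^{(s)})$ for $s=1,2$, and define
\[
f=\tr M^{(1)}\cdot\tr M^{(2)}\cdot\det[M^{(1)},M^{(2)}],\qquad \fD=\{0\}\cup\{E\in\R:f(E)=0\}.
\]
The next lemma is essentially contained in \cite[Theorem 2.1]{BDF} and \cite[Theorem 2.3]{DFHKS}. We include a short proof. The real projective line is denoted by $\PP$.

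\begin{lemma}\label{l:D}
The entire function $f$ is not identically zero, so $\fD$ is discrete. For $E\in\R\setminus\fD$, the matrices $M^{(1)}(E)$ and $M^{(2)}(E)$ have no common eigenvector in $\C^2$ and no common invariant probability measure on $\PP$.
\end{lemma}

\begin{proof}
A common eigenvector lies in the kernel of the commutator. By Furstenberg's lemma \cite{Fu}, a subgroup of $\SL(2,\R)$ with an invariant probability measure on $\PP$ is conjugate to a group of rotations or preserves a set of one or two lines. In that case our matrices have a common eigenvector, or one of them swaps two lines and has trace zero. This proves the second assertion.

For $B=\left[\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right]\in\SL(2,\R)$ we have
\[
\tr BT(k^2,\ell)=(\alpha+\delta)\cos k\ell+(\gamma/k-\beta k)\sin k\ell .
\]
This is not identically zero, since $\alpha+\delta=\beta=\gamma=0$ contradicts $\det B=1$. It vanishes somewhere in $[\pi/\ell,2\pi/\ell]$. Hence $M^{(1)}(E)$ is conjugate to a rotation for $E$ in some open interval.

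Suppose $f\equiv0$, so that $\det[M^{(1)},M^{(2)}]\equiv0$. The commutator of a rotation with a real matrix is symmetric and traceless, so it vanishes when its determinant does. Thus $M^{(1)}$ and $M^{(2)}$ commute on an interval, and hence for all $z$.

Take $z=-\kappa^2$, $p=(1,\kappa)^\top$, and $q=\frac12(1,1/\kappa)^\top$. Then $T(z,\ell)=e^{\kappa\ell}pq^\top+e^{-\kappa\ell}(I_2-pq^\top)$. The coefficient of $e^{\kappa(\ell^{(1)}+\ell^{(2)})}$ in the commutator is a Laurent polynomial in $\kappa$. Letting $\kappa\to\infty$ shows that it vanishes identically, that is,
\[
(q^\top B^{(2)}p)\,B^{(1)}p=(q^\top B^{(1)}p)\,B^{(2)}p .
\]
Here $2q^\top Bp=\alpha+\delta+\beta\kappa+\gamma/\kappa\not\equiv0$. So $B^{(1)}p$ and $B^{(2)}p$ are parallel for infinitely many $\kappa$, which forces $B^{(2)}=\pm B^{(1)}$. By Hypothesis~\ref{hyp2}, $\ell^{(1)}\neq\ell^{(2)}$. The commutation relation now says that $B^{(1)}$ commutes with $T(z,\ell^{(1)}-\ell^{(2)})$. Hence $B^{(1)}p$ is parallel to $p$ for every $\kappa>0$, and $B^{(1)}=\pm I_2$. This is a contradiction.
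\end{proof}

\begin{theorem}\label{t:trans}
For $E_0\in\R\setminus\fD$ there are $\delta,c,C>0$ with the following property. Let $|\lambda-E_0|\le\delta$ and $n\ge1$, and fix $x_0,y_n\in\PP$. Define $x_i=M_i(\lambda)x_{i-1}$ and $y_{i-1}=M_i(\lambda)^{-1}y_i$ for $1\le i\le n$, and let $\vartheta_i\in[0,\pi/2]$ be the angle between $x_i$ and $y_i$. Then
\[
\bbE\prod_{i=0}^n\cos^2\vartheta_i\le Ce^{-cn}.
\]
\end{theorem}

\begin{proof}
The functions $\sum_{s=1,2}(f_s\circ M^{(s)}(E_0)-f_s)$, with $f_s\in C(\PP,\R)$, form a linear space. This space contains a strictly positive function. Otherwise the Hahn--Banach theorem would give a probability measure annihilating it, contrary to Lemma~\ref{l:D}. After approximating and scaling, we obtain Lipschitz functions $f_1,f_2$ with
\[
\sum_s\big(f_s(M^{(s)}(E_0)x)-f_s(x)\big)\ge3,\qquad x\in\PP .
\]
Choose $\delta$ and neighborhoods $\mathcal U_s$ of $(\ell^{(s)},B^{(s)})$ such that
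\[
|f_s(BT(\lambda,\ell)x)-f_s(M^{(s)}(E_0)x)|\le\tfrac12
\]
for all $(\ell,B)\in\mathcal U_s$, $|\lambda-E_0|\le\delta$, and $x\in\PP$. Put $\eta_{s,i}=\chi_{\mathcal U_s}(\omega_i)/\wti\mu(\mathcal U_s)$ and
\[
D_i=\sum_s\big(\eta_{s,i}f_s(x_i)-f_s(x_{i-1})\big),\qquad D_i'=\sum_s(\eta_{s,i}-1)f_s(y_i).
\]
These variables are uniformly bounded. The line $x_{i-1}$ depends only on $\omega_1,\dots,\omega_{i-1}$, and $y_i$ depends only on $\omega_{i+1},\dots,\omega_n$. Hence
\[
\bbE(D_i\mid\omega_1,\dots,\omega_{i-1})\ge2,\qquad \bbE(D'_i\mid\omega_{i+1},\dots,\omega_n)=0 .
\]
Apply Azuma's inequality forward to $D_i$ and backward to $D_i'$. With probability at least $1-2e^{-cn}$ we get
\begin{align*}
n\le\sum_{i=1}^n(D_i-D_i')&=\sum_{i,s}(\eta_{s,i}-1)\big(f_s(x_i)-f_s(y_i)\big)+\sum_s\big(f_s(x_n)-f_s(x_0)\big)\\
&\le C\sum_{i=1}^n\sin\vartheta_i+C .
\end{align*}
For large $n$, the Cauchy--Schwarz inequality gives $\sum\sin^2\vartheta_i\ge c'n$ on this event. There the product is at most $e^{-c'n}$.
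\end{proof}

\begin{lemma}\label{l:ac}
Almost surely, $H$ has no absolutely continuous spectrum.
\end{lemma}

\begin{proof}
For $z\in\C_+$, let $m_j^\pm(z)$ be the slope $u'(t_j^+)/u(t_j^+)$ of the solution that is square integrable at $\pm\infty$. By Weyl theory, $\pm m_j^\pm$ are Herglotz functions. By Fubini's theorem, for almost every $\lambda\notin\fD$ the boundary values $m_j^\pm=m_j^\pm(\lambda+\bfi0)$ exist almost surely. Fix such a $\lambda$.

The group $\SL(2,\R)$ acts on slopes, preserves $\C_+$, and acts on it by hyperbolic isometries. We have $m_1^+=M_1(\lambda)m_0^+$, where $m_1^+$ is independent of $M_1$ and has the same law as $m_0^+$. Hence the function
\[
\Phi(\zeta)=\bbE\big(e^{-\dist(\zeta,m_0^+)};\ m_0^+\in\C_+\big),\qquad\zeta\in\C_+,
\]
satisfies $\Phi(\zeta)=\bbE\,\Phi(M_1(\lambda)\zeta)$. It is continuous and tends to zero at infinity in the hyperbolic metric. If $\Phi\not\equiv0$, the set where it is maximal is compact, and each $M^{(s)}(\lambda)$ maps this set into itself. An isometry that maps a compact set into itself maps it onto itself, and so fixes its circumcenter. This gives a common eigenvector, contrary to Lemma~\ref{l:D}. So $m_0^+$ is almost surely real, and likewise $m_0^-$.

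Thus, almost surely, $m_0^\pm(\lambda+\bfi0)$ are real for almost every $\lambda$. They are also distinct for almost every $\lambda$, since $m_0^+-m_0^-$ is a Herglotz function. The Green function is the product of the two Weyl solutions divided by their Wronskian. Hence $\langle\phi,(H-\lambda-\bfi0)^{-1}\phi\rangle$ is real for almost every $\lambda$ whenever $\phi$ has compact support, and the lemma follows.
\end{proof}

\section{Eigenfunction Correlators}

\subsection{Finite Volume}
Let $H^N$ be the restriction of $H$ to $(t_{-N},t_N)$ with Dirichlet conditions. Compactly supported functions form a core for $H$, so $H^N\oplus0\to H$ in the strong resolvent sense.

Fix a compact interval $I\subset\R\setminus\fD$. Constants $C,c>0$ may depend on $I$ and $\wti\mu$, but never on $N$. The symbol $\sum_E$ denotes a sum over the eigenvalues of $H^N$ in $I$. Let $\psi_E$ be the corresponding real normalized eigenfunctions, and put
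\[
\Psi_j=(\psi_E(t_j^+),\psi_E'(t_j^+))^\top,\qquad r_j=|\Psi_j|,\qquad w_j=\|\psi_E\|_{L^2(Z_j)},
\]
where $Z_j=\{x\in\Delta_j:\dist(x,\partial\Delta_j)<1\}$.

Divide $Z_j$ into a fixed large number of intervals of equal length $\eta$, so that $\eta^2\max_I|E|\le1/2$. On each of them, the $L^2$ distance from $\psi_E$ to the affine functions is at most $\eta^2\|\psi_E''\|\le\frac12\|\psi_E\|$. So there are orthonormal functions $\phi_{j,1},\dots,\phi_{j,d}\in L^2(Z_j)$, with $d=d(I)$, which up to translation depend only on $\ell_j$ and satisfy
\begin{equation}\label{test}
w_j^2\le2\sum_{a=1}^d|\langle\phi_{j,a},\psi_E\rangle|^2,\qquad\text{and hence}\qquad\sum_Ew_j^2\le2d .
\end{equation}
Since $0\notin I$, the explicit form of the solutions on a cell gives
\begin{equation}\label{cell}
\|\chi_j\psi_E\|^2\le C(1+\ell_j)w_j^2,\qquad\text{and}\qquad\|\chi_j\psi_E\|\le Cw_j\ \text{ if }I\subset(-\infty,0).
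\end{equation}
It also gives $r_{j-1}+r_j\le\kappa(\omega_j)w_j$ for a finite function $\kappa$. Finally, \eqref{sob} and \eqref{test} show that
\begin{equation}\label{wide}
\sum_Er_{j-1}^2\le C\qquad\text{if $\Delta_j$ is wide}.
\end{equation}

We need some standard facts about model spaces \cite{dB,Cl,GMR}. Let $\mathcal H^2$ be the Hardy space of $\C_+$, with the norm of $L^2(\R)$. Let $\Theta$ be an inner function in $\C_+$ that is meromorphic in $\C$. The functions in $K_\Theta=\mathcal H^2\ominus\Theta\mathcal H^2$ extend analytically across $\R$. The reproducing kernel of $K_\Theta$ at $\zeta\in\C_+\cup\R$ is
\[
k_\zeta(z)=\frac{\bfi}{2\pi}\,\frac{1-\overline{\Theta(\zeta)}\Theta(z)}{z-\bar\zeta},\qquad\text{and}\qquad\|k_\lambda\|^2=\frac{|\Theta'(\lambda)|}{2\pi}\ \text{ for }\lambda\in\R .
\]
Kernels at distinct real points where $\Theta=1$ are orthogonal. Bessel's inequality therefore gives
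\begin{equation}\label{clark}
\sum_{\lambda\in\R:\ \Theta(\lambda)=1}\frac{2\pi|F(\lambda)|^2}{|\Theta'(\lambda)|}\le\|F\|^2,\qquad F\in K_\Theta .
\end{equation}
Moreover $K_{\Theta\Theta_1}=K_\Theta\oplus\Theta K_{\Theta_1}=K_{\Theta_1}\oplus\Theta_1K_\Theta$, so
\begin{equation}\label{prod}
F\in K_\Theta\quad\Longrightarrow\quad\tfrac12(1\pm\Theta_1)F\in K_{\Theta\Theta_1}.
\end{equation}

\subsection{The Main Estimate}
Let $-N<p<p+n<N$. We freeze all $\omega_j$ with $j$ outside the \emph{window} $(p,p+n]$, and write $\bbE'$ for integration over the remaining variables. Functions on $\Delta_j$ are identified with functions on $(0,\ell_j)$. The matrix $A$ and the function $\phi$ below may depend on the frozen variables.

\begin{theorem}\label{t:key}
Let $A\in\SL(2,\R)$ and $|k|<N$. Suppose that either $k\le p$ and $\phi\in L^2(t_{-N},t_k)$, or $k\ge p+n$ and $\phi\in L^2(t_k,t_N)$. Then
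\[
\bbE'\sum_E\frac{|\langle\phi,\psi_E\rangle|^2}{1+|A\Psi_k|^2\sum_{i=p}^{p+n}r_i^{-2}}\le Ce^{-cn}\|\phi\|^2,
\]
where $C,c>0$ depend only on $I$ and $\wti\mu$.
\end{theorem}

\begin{proof}
Let $u^\pm(z)$ be the solution with $\bu^\pm=(0,1)^\top$ at the endpoint $t_{\pm N}$. It is entire in $z$ and real for real $z$. Let $\|\cdot\|_-$ and $\|\cdot\|_+$ be the $L^2$ norms on $(t_{-N},t_k)$ and $(t_k,t_N)$.

\emph{Inner functions.} Put $a^\pm=A\bu_k^\pm(z)$ and
\[
e^\pm=a_1^\pm\mp\bfi a_2^\pm,\qquad\Theta^\pm=\frac{a_1^\pm\pm\bfi a_2^\pm}{e^\pm},\qquad\Theta_*=\Theta^-\Theta^+ .
\]
The matrix $A$ preserves $W$, so \eqref{lag} gives
\begin{equation}\label{kernel}
\frac1\pi\,\frac{\langle u^\pm(\zeta),u^\pm(z)\rangle_\pm}{\overline{e^\pm(\zeta)}\,e^\pm(z)}=\frac{\bfi}{2\pi}\,\frac{1-\overline{\Theta^\pm(\zeta)}\Theta^\pm(z)}{z-\bar\zeta}.
\end{equation}
Clearing denominators and taking $\zeta=z$ shows that $e^\pm\neq0$ and $|\Theta^\pm|<1$ in $\C_+$. On $\R$ we have $|e^\pm|=|a^\pm|\ne0$ and $|\Theta^\pm|=1$. So $\Theta^\pm$ are inner, and \eqref{kernel} yields $|(\Theta^\pm)'|=2\|u^\pm\|_\pm^2/|a^\pm|^2$ on $\R$.

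The arguments of inner functions increase along $\R$, so the moduli of their derivatives add under multiplication. At an eigenvalue $E$, both $u^\pm$ are multiples of $\psi_E$. Therefore
\[
\Theta_*(E)=1,\qquad|\Theta_*'(E)|=2|A\Psi_k|^{-2}.
\]
For $p\le i\le p+n$, let $\Theta_i$ be the function obtained in the same way from $(i,I_2)$ in place of $(k,A)$. Then $\Theta_i(E)=1$ and $|\Theta_i'(E)|=2r_i^{-2}$. For real $\lambda$ we have $\frac12|1+\Theta_i(\lambda)|=\cos\vartheta_i(\lambda)$, where $\vartheta_i$ is the angle between the lines spanned by $\bu_i^-$ and $\bu_i^+$. Set $\Theta=\Theta_*\prod_{i=p}^{p+n}\Theta_i$.

\emph{The transform of $\phi$.} Take the sign $-$ if $k\le p$, and the sign $+$ if $k\ge p+n$. Define
\[
h(z)=\frac{\langle\phi,u^\pm(z)\rangle_\pm}{\sqrt\pi\,e^\pm(z)} .
\]
By \eqref{kernel}, the antilinear map $\phi\mapsto h$ sends $u^\pm(\zeta)/(\sqrt\pi e^\pm(\zeta))$ to the reproducing kernel of $K_{\Theta^\pm}$ at $\zeta\in\C_+$. It is isometric on the span of these vectors and vanishes on their orthogonal complement. Hence $h\in K_{\Theta^\pm}\subset K_{\Theta_*}$ and $\|h\|\le\|\phi\|$. Note that $h$ depends only on the frozen variables. At an eigenvalue,
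\begin{equation}\label{summand}
\frac{2\pi|h(E)|^2}{|\Theta'(E)|}=\frac{|\langle\phi,\psi_E\rangle|^2}{1+|A\Psi_k|^2\sum_ir_i^{-2}} .
\end{equation}

\emph{Localization in energy.} Fix $E_0\in I$, let $b(z)=(z-E_0-\bfi)/(z-E_0+\bfi)$, and put
\[
F=h\,\Big(\frac{1-b}2\Big)^n\prod_{i=p}^{p+n}\frac{1+\Theta_i}2 .
\]
By \eqref{prod}, $F\in K_{\Theta b^n}$. On $\R$ we have
\[
|F(\lambda)|^2=|h(\lambda)|^2\big(1+(\lambda-E_0)^2\big)^{-n}\prod_i\cos^2\vartheta_i(\lambda).
\]
The vectors $\bu_p^-$ and $\bu_{p+n}^+$ are frozen, so Theorem~\ref{t:trans} applies when $|\lambda-E_0|\le\delta$. For other $\lambda$, the middle factor is at most $(1+\delta^2)^{-n}$. Thus, for some $c_1>0$,
\begin{equation}\label{Fsmall}
\bbE'\|F\|^2\le Ce^{-c_1n}\|\phi\|^2 .
\end{equation}
Let $I_0$ be a neighborhood of $E_0$ in $I$ on which $1+(\lambda-E_0)^2\le e^{c_1/2}$. Then $|h(E)|^2\le e^{c_1n/2}|F(E)|^2$ for eigenvalues $E\in I_0$.

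Write $F=F_1+\Theta F_2$ with $F_1\in K_\Theta$ and $F_2\in K_{b^n}$. Since $|b'|\le2$ on $\R$, we have $|F_2(\lambda)|^2\le n\|F_2\|^2/\pi$. Suppose that the window contains a wide cell $\Delta_j$. Then $|\Theta'(E)|\ge2r_{j-1}^{-2}$, so \eqref{clark} and \eqref{wide} give
\[
\sum_{E\in I_0}\frac{2\pi|F(E)|^2}{|\Theta'(E)|}\le2\|F_1\|^2+2n\|F_2\|^2\sum_Er_{j-1}^2\le Cn\|F\|^2 .
\]
The probability that the window contains no wide cell is exponentially small in $n$, and the sum of \eqref{summand} is always at most $\|\phi\|^2$. Together with \eqref{Fsmall}, this proves the estimate for the sum over $E\in I_0$. Finitely many sets $I_0$ cover $I$.
\end{proof}

Suppose that $j\le k\le p$ or $p+n\le k<j$. By \eqref{test} and Theorem~\ref{t:key},
\begin{equation}\label{key2}
\bbE'\sum_E\frac{w_j^2}{1+|A\Psi_k|^2\sum_{i=p}^{p+n}r_i^{-2}}\le Ce^{-cn}.
\end{equation}
Let $\cS(k,A;p,n)$ be the set of eigenvalues in $I$ for which $r_i\ge|A\Psi_k|$ for all $p\le i\le p+n$. On this set the denominator in \eqref{key2} is at most $n+2$. After decreasing $c$, we obtain
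\begin{equation}\label{stuck}
\bbE'\sum_{E\in\cS(k,A;p,n)}w_j^2\le Ce^{-cn}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:dyn}]
We claim that
\begin{equation}\label{corr}
\bbE\sum_Ew_0w_n\le Ce^{-c|n|},\qquad|n|<N .
\end{equation}
Let $n\ge3$ and $m=\lfloor(n-1)/2\rfloor$. Given $E$, let $k$ minimize $r_k$ over $0\le k\le n-1$. If $k+m\le n-1$, then $E\in\cS(k,I_2;k,m)$. Otherwise $k\ge m$ and $E\in\cS(k,I_2;k-m,m)$. Apply \eqref{stuck} with $j=0$ in the first case and with $j=n$ in the second. The Cauchy--Schwarz inequality and \eqref{test} then bound the left side of \eqref{corr} by $C(ne^{-cm})^{1/2}$. The case $n\le-3$ is the same with the two cells exchanged, and \eqref{test} covers $|n|\le2$.

Let $g$ be continuous with $|g|\le\chi_I$. By \eqref{cell} and strong resolvent convergence,
\[
\|\chi_ng(H)\chi_0\|\le C\sqrt{(1+\ell_0)(1+\ell_n)}\ \liminf_{N\to\infty}\sum_Ew_0w_n .
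\]
Approximation with respect to spectral measures extends this to Borel functions with $|g|\le1$ that vanish outside the interior of $I$. Since $I$ may be enlarged slightly, Fatou's lemma gives part (i).

For part (ii), which we now prove also in the presence of separated conditions, note that $Q_n\le C_\omega e^{-c|n|/2}$ by the Borel--Cantelli lemma. If $\bbE\log^+\ell<\infty$, then almost surely $\ell_n+|t_n|\le e^{o(|n|)}$. Hence the bounds in (i) remain summable after multiplication by $\sup_{\Delta_n}|x|^p$. If $\bbE\ell<\infty$, then $t_n/n\to\bbE\ell$, and we may multiply by $\sup_{\Delta_n}e^{c'|x|}$ for small $c'$. By stationarity, the same is true with any $\chi_j$ in place of $\chi_0$. It remains to note that $\mathcal K$ meets finitely many cells, and that every $I$ lies in one of a fixed countable family of admissible intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:And}]
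Take $\Delta_j=Z_j=\{j\}$ with counting measure, and
\[
\bu_j=\begin{bmatrix}u(j+1)\\u(j)\end{bmatrix},\qquad M_j(z)=M(z,v_j)=\begin{bmatrix}z-v_j&-1\\1&0\end{bmatrix}.
\]
Then \eqref{lag} holds with the integral replaced by the sum over $(i,j]$. Let $H^N$ be the restriction of $H$ to $(-N,N]$, and let $u^\pm$ be defined by $\bu^-_{-N}=(1,0)^\top$ and $\bu^+_N=(0,1)^\top$. Estimate \eqref{test} holds with the single function $\delta_j$, and \eqref{wide} holds for every $j$.

For distinct $v,v'$ in the support of the distribution,
\[
M(E,v)M(E,v')^{-1}=\begin{bmatrix}1&v'-v\\0&1\end{bmatrix},\qquad M(E,v')^{-1}M(E,v)=\begin{bmatrix}1&0\\v-v'&1\end{bmatrix}.
\]
These matrices have no common invariant probability measure on $\PP$. So Theorem~\ref{t:trans} holds at every $E_0\in\R$. The proofs of Theorem~\ref{t:key} and \eqref{corr} use nothing else about the model. Finitely supported vectors form a core, so the stated bound follows as above.

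Almost surely, then, $\sup_{|g|\le\chi_I}|\langle\delta_n,g(H)\delta_j\rangle|$ decays exponentially in $n$ for every $j$ and $I$. The RAGE theorem \cite{AW} shows that the spectrum is pure point. Eigenvalues are simple, so the choice $g=\chi_{\{E\}}$ gives exponential decay of the eigenfunctions.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We continue to assume Hypothesis~\ref{hyp2}. We first give a criterion for localization in $I$. We then verify it for negative energies, and for positive energies when $J<\infty$.

\subsection{A Criterion for Localization}

\begin{lemma}\label{l:crit}
Let $\epsilon_n=C_\omega e^{-c'|n|}$, where $c'>0$ and $0<C_\omega<\infty$ almost surely. Put
\[
\cB_n=\{E:\|\chi_n\psi_E\|>\epsilon_nw_0\},\qquad\beta_n=\liminf_{N\to\infty}\sum_{E\in\cB_n}w_0^2 .
\]
If $\sum_n\bbE\beta_n<\infty$, then almost surely the spectrum of $H$ in the interior of $I$ is pure point, and the corresponding eigenfunctions satisfy \eqref{decay}.
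\end{lemma}

\begin{proof}
Fix $\omega$ with $\sum_n\beta_n<\infty$. Let $g$ be continuous with $|g|\le\chi_I$, and let $\phi\in L^2(\Delta_0)$ be a unit vector. Split the eigenfunction expansion of $g(H^N)\phi$ according to whether $E\in\cB_n$. Use orthogonality for the terms in $\cB_n$ and the triangle inequality for the others. By \eqref{test} and \eqref{cell}, letting $N\to\infty$ gives
\[
\|\chi_ng(H)\phi\|\le C\sqrt{1+\ell_0}\,\big(\beta_n^{1/2}+\epsilon_n\big).
\]
Hence $\sum_n\sup_t\|\chi_ne^{-\bfi tH}g(H)\phi\|^2<\infty$. The operator $\chi_{\mathcal K}(H-\bfi)^{-1}$ is compact for compact $\mathcal K$. By the RAGE theorem, $g(H)\phi$ lies in the pure point subspace. By stationarity this holds for $\phi$ in any cell, which proves the first assertion.

Let $\psi$ be a normalized eigenfunction of $H$ whose eigenvalue $E_*$ lies in the interior of $I$. Suppose that $\|\chi_n\psi\|\ge3\epsilon_n$ for some $n$. Put
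\[
\varphi=\frac{\chi_n\psi}{\|\chi_n\psi\|^2},\qquad\phi_a'=\phi_{0,a}-\langle\psi,\phi_{0,a}\rangle\varphi,
\]
so that $\phi_a'\perp\psi$. For $E\notin\cB_n$ we have $|\langle\varphi,\psi_E\rangle|\le w_0/3$. By \eqref{test} and Bessel's inequality,
\[
w_0^2\le4\sum_a|\langle\phi_a',\psi_E\rangle|^2+\tfrac49w_0^2,\qquad\text{so}\qquad w_0^2\le8\sum_a|\langle\phi_a',\psi_E\rangle|^2 .
\]
Multiply by $|g(E)|^2$, sum over $E\notin\cB_n$, and let $N\to\infty$. For every unit vector $\phi\in L^2(Z_0)$ we obtain
\[
\|g(H)\phi\|^2\le\beta_n+8\sum_a\|g(H)\phi_a'\|^2 .
\]
Now let $g\to\chi_{\{E_*\}}$. Since $E_*$ is simple, the last sum tends to zero, and so $\|\psi\|^2_{L^2(Z_0)}\le\beta_n$. The left side is positive and $\beta_n\to0$. Hence $\|\chi_n\psi\|<3\epsilon_n$ for all large $|n|$.
\end{proof}

\subsection{Positive Energies}
Let $I\subset(0,\infty)\setminus\fD$. Choose $\Gamma\ge1$ such that $\|T(E,\ell)\|\le e^\Gamma$ for all $E\in I$ and $\ell>0$. With $X_j=1+\log\|B_j\|$ and $Y_j=1+\log^+\ell_j$, we have
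\begin{equation}\label{steps}
|\log r_j-\log r_{j-1}|\le\Gamma X_j,\qquad\|\chi_j\psi_E\|^2\le Ce^{Y_j}\max(r_{j-1},r_j)^2 .
\end{equation}
Put $A_j=(B_jB_j^\top)^{-1/4}\in\SL(2,\R)$. The singular value decomposition of $B_j$ gives $|A_jB_jv|\le\|B_j\|^{-1/2}(|v|+|B_jv|)$ for all $v$. Therefore
\begin{equation}\label{mid}
|A_j\Psi_j|\le e^\Gamma\|B_j\|^{-1/2}(r_{j-1}+r_j).
\end{equation}
One may think of $A_j\Psi_j$ as the value of the eigenfunction halfway through the $j$th barrier.

\begin{theorem}\label{t:pos}
If $J<\infty$, then the hypothesis of Lemma~\ref{l:crit} holds for $I$.
\end{theorem}

\begin{proof}
We treat $n>0$. For $n<0$, replace $r_i$ by $r_{-1-i}$ and $\omega_j$ by $\omega_{-j}$, and use \eqref{key2} and \eqref{stuck} in the case $p+n\le k<j$. The argument is then identical, because \eqref{steps} and \eqref{mid} are symmetric in $r_{j-1}$ and $r_j$.

Define a finite measure on pairs $(\omega,E)$ by $\bP(\mathcal E)=\bbE\sum_Ew_0^2\chi_{\mathcal E}$. If $\mathcal E$ depends only on $\omega$, then $\bP(\mathcal E)\le2d\,\mu(\mathcal E)$ by \eqref{test}. Put
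\[
L_j=\log(r_0/r_j),\qquad L_n^*=\max_{0\le j\le n}L_j,\qquad\cS(k,m)=\cS(k,I_2;k,m).
\]
In this proof $c$ is a fixed constant for which \eqref{key2} and \eqref{stuck} hold, and $N$ is large compared with $n$. Taking $k=p=0$ and $A=I_2$ in \eqref{key2} gives
\begin{equation}\label{crude}
\bP(L_n^*<y)\le Cne^{2y-cn},\qquad y\ge0 .
\end{equation}

\begin{step}
For every $q>0$ there is $C_q$ such that
\begin{equation}\label{renew}
\bP(L_n^*<y)\le C_q\big(U(y)/n\big)^q,\qquad n\ge1,\ y\ge1 .
\end{equation}
This remains true if the variables $\omega_j$ with $j\notin[1,n]$ are frozen.
\end{step}

All estimates in this step, and also \eqref{crude}, hold with those variables frozen. Put $\tau=n/U(y)\le n$. We may assume that $\tau$ exceeds a large constant depending on $q$. If $\fa(y)\le\sqrt\tau$, then $y\le n/\sqrt\tau$, and \eqref{renew} follows from \eqref{crude}. So assume $\fa(y)>\sqrt\tau$.

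Let $m=\lceil(q+1)c^{-1}\log\tau\rceil$. Choose $K\ge1$, depending on $q$ but not on $\tau$, so large that $\wti\mu(X\le K)^{2m}\ge\tau^{-1/2}$. Put
\[
\Lambda=\Gamma Km,\qquad\xi_j=\min(X_j,y)\,\chi_{\{X_j\ge16\Lambda\}} .
\]
Since $\Lambda=O(\log\tau)$, we have $\bbE\xi_j\ge\fa(y)-16\Lambda\ge\fa(y)/2$.

Place $\lfloor n/(2m+1)\rfloor$ disjoint blocks $[j-m,j+m]$ in $[1,n]$. Call the center $j$ of a block \emph{calm} if $X_i\le K$ for all other $i$ in the block. Call it \emph{obstructed} if $E\in\cS(j,A_j;j,m)$, or if $E\in\cS(k,j-1-k)$ for some $0\le k\le j-1-m$. None of the windows involved contains $j$. We may therefore apply \eqref{stuck} with $\omega_j$ frozen and sum over $k$, which gives
\begin{equation}\label{obs}
\int\xi_j\,\chi_{\{j\text{ obstructed}\}}\,d\bP\le Ce^{-cm}\fa(y).
\end{equation}

Suppose that $j$ is calm and unobstructed and that $X_j\ge16\Lambda$. The minimum of $r_0,\dots,r_{j-1}$ is then attained at some $k\ge j-m$, so \eqref{steps} gives $L_{j-1}\ge L_{j-1}^*-\Lambda$. Also, there is $i\in[j,j+m]$ with $r_i<|A_j\Psi_j|$. Since $r_j\le e^\Lambda r_i$, inequality \eqref{mid} gives
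\[
r_i<e^{\Gamma-(X_j-1)/2}\big(r_{j-1}+e^\Lambda r_i\big)\le e^{\Gamma-(X_j-1)/2}\,r_{j-1}+\tfrac12r_i .
\]
Hence $L_i\ge L_{j-1}+(X_j-1)/2-\Gamma-\log2$, and so
\[
L^*_{j+m}\ge L^*_{j-1}+X_j/2-4\Lambda\ge L^*_{j-1}+X_j/4 .
\]
The sequence $L^*$ is nondecreasing and $L_0^*=0$. Summing over the centers, we find
\[
4L_n^*\ge\Sigma_1-\Sigma_2,\qquad\Sigma_1=\sum_{j\text{ calm}}\xi_j,\qquad\Sigma_2=\sum_{j\text{ obstructed}}\xi_j .
\]

The blocks make independent contributions to $\Sigma_1$, each lying in $[0,y]$. Since $n\fa(y)=\tau y$, we have $\bbE\Sigma_1\ge y\sqrt\tau/(8m+4)$. Using $e^{-x}\le1-x/2$ on $[0,1]$, we get
\[
\mu(\Sigma_1<5y)\le e^5\,\bbE e^{-\Sigma_1/y}\le\exp\Big(5-\frac{\sqrt\tau}{16m+8}\Big)\le C_q\tau^{-q}.
\]
By \eqref{obs} and Markov's inequality, $\bP(\Sigma_2>y)\le C\tau e^{-cm}\le C\tau^{-q}$. Outside these two events, $L_n^*\ge y$. This proves \eqref{renew}.

\begin{step}
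For $n\ge2$, we have $\bP(L_n<L_n^*/2)\le Cn^{-3/2}\log^4n$.
\end{step}

The function $U$ is continuous with $U(1)=1$, and $U(y)\to\infty$ because $X$ is finite. Choose $y_n\ge1$ with $U(y_n)=n^{3/4}$, and let $m=\lceil3c^{-1}\log n\rceil$. By \eqref{renew} with $q=8$ and by \eqref{stuck}, the following holds outside a set of $\bP$-measure $Cn^{-2}$: we have $L_n^*\ge y_n$, and $E\notin\cS(k,m)$ for all $0\le k\le n$.

Suppose in addition that $L_n<L_n^*/2$. Take $k<n$ with $L_k=L_n^*$. There is $i\in(k,k+m]$ with $L_i>L_k$, and necessarily $i>n$. Both $L_k-L_n$ and $L_i-L_n$ exceed $y_n/2$. By \eqref{steps}, each of the intervals $(n-m,n]$ and $(n,n+m]$ contains an index $j$ with $X_j\ge y_n/(2\Gamma m)$. Markov's inequality for $\min(X,y_n)$ gives
\[
\wti\mu\big(X\ge y_n/(2\Gamma m)\big)\le2\Gamma m/U(y_n)=2\Gamma mn^{-3/4}.
\]
By independence, the probability that both indices exist is at most $4\Gamma^2m^4n^{-3/2}$.

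\begin{step}
We have $\sum_{n>0}\bbE\beta_n<\infty$ for a suitable choice of $\epsilon_n$.
\end{step}

Freeze $\omega_n$ and apply \eqref{renew} with $q=2$. Since $U(2y)\le2U(y)$, we obtain
\[
\bP(L_{n-1}^*<2Y_n)\le C\,\bbE\min\big(1,U(Y)^2/n^2\big),\qquad n\ge2 .
\]
The sum of the right side over $n$ is at most $C\,\bbE U(Y)=CJ<\infty$. Combine this with Step 2 and \eqref{crude}. Outside sets whose $\bP$-measures are bounded by a summable sequence independent of $N$, we have
\[
\min(L_{n-1},L_n)\ge L_{n-1}^*/2,\qquad L_{n-1}^*\ge\max(2Y_n,cn/4).
\]
There \eqref{steps} and $r_0\le\kappa(\omega_0)w_0$ give
\[
\|\chi_n\psi_E\|^2\le Cr_0^2e^{Y_n-L^*_{n-1}}\le C\kappa(\omega_0)^2e^{-cn/8}w_0^2 .
\]
Take $\epsilon_n^2=C\kappa(\omega_0)^2e^{-c|n|/8}$ and apply Fatou's lemma.
\end{proof}

The converse rests on the following form of Erickson's criterion \cite{Er}.

\begin{lemma}\label{l:noev}
If $J=\infty$, then almost surely $H$ has no positive eigenvalues.
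\end{lemma}

\begin{proof}
Let $S_n=X_1+\dots+X_n$, $S_0=0$, and $\nu(y)=\#\{n\ge0:S_n<y\}$. Markov's inequality for $\sum_j\min(X_j,y)$ gives $\mu(S_n\ge y)\le n/U(y)$. Hence $\nu(y)\ge U(y)/2$ with probability at least $1/2$.

Fix an integer $\gamma\ge1$, let $P_Y$ be the law of $Y$, and put
\[
\Sigma=\sum_{n\ge1}\mu\big(Y_n>\gamma S_{n-1}\mid\omega_1,\dots,\omega_{n-1}\big)=\int\nu(y/\gamma)\,dP_Y(y).
\]
By the Hewitt--Savage law, $\{\Sigma<\infty\}$ has probability $0$ or $1$. In the latter case, some event $G=\{\Sigma\le R\}$ has probability at least $3/4$. Then
\[
R\ge\bbE(\Sigma\chi_G)\ge\frac18\int U(y/\gamma)\,dP_Y(y)\ge\frac J{8\gamma}=\infty,
\]
which is absurd. So $\Sigma=\infty$ almost surely. By L\'evy's extension of the Borel--Cantelli lemma, almost surely, for every $\gamma$ we have $Y_n>\gamma S_{n-1}$ infinitely often.

Let $u\ne0$ be a solution at an energy $E>0$. There are $c_E,\Gamma_E>0$ such that, whenever $\ell_n\ge1$,
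\[
\|\chi_nu\|^2\ge c_E\ell_n|\bu_{n-1}|^2\ge c_Ee^{Y_n-1-2\Gamma_ES_{n-1}}|\bu_0|^2 .
\]
Taking $\gamma>2\Gamma_E+1$ shows that the right side is unbounded. Hence $u\notin L^2(\R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Part (i) and the separated case were settled in Section~\ref{s:setup}. The set $\fD$ is countable, so \eqref{noatom} gives $\chi_\fD(H)=0$ almost surely. Cover $\R\setminus\fD$ by the interiors of countably many compact intervals $I\subset\R\setminus\fD$.

Suppose $I\subset(-\infty,0)$. Take $\epsilon_n=Ce^{-c|n|/2}$, with $C$ from \eqref{cell} and $c$ from \eqref{corr}. Then $w_0\le e^{c|n|/2}w_n$ on $\cB_n$, so \eqref{corr} and Fatou's lemma give $\bbE\beta_n\le Ce^{-c|n|/2}$. Thus Lemma~\ref{l:crit} applies to negative energies, whatever the value of $J$. If $J<\infty$, it also applies to positive energies by Theorem~\ref{t:pos}. This proves (ii) and the first assertion of (iii).

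If $J=\infty$, then the spacings are almost surely unbounded. Weyl sequences supported in long cells show that $[0,\infty)$ lies in the spectrum. By Lemmas~\ref{l:ac} and \ref{l:noev}, and because $0\in\fD$, the spectrum there is purely singular continuous.
\end{proof}

\end{document}
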